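# The conformal Calabi–Yau problem for thin ends: Cantor sets of dimension 1/2 and a Wiener-type test

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compact Riemann surface contains a Cantor set of Hausdorff dimension 1/2 whose complement admits a complete bounded conformal minimal immersion into $\mathbb R^3$. This answers a question of Forstnerič, who asked for a set of zero area. On the sphere, the dimension 1/2 is optimal for immersions with a single-valued spinor. In every codimension we prove a Wiener-type condition that each boundary point of the parameter domain must satisfy. It answers a problem of Alarcón and Forstnerič in the negative and gives an exact criterion for a class of non-isolated point ends.

## 1. Introduction

The conformal Calabi–Yau problem asks which open Riemann surfaces admit a complete bounded conformal minimal immersion into $\mathbb R^n$. Let $\Sigma$ be a compact connected Riemann surface. Such immersions into $\mathbb R^3$ are known for:

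- the disc (Nadirashvili [N]) and all bordered Riemann surfaces (Alarcón–Forstnerič [AF1]; see also [ADFL]);
- domains in $\Sigma$ whose complement is a countable union of disjoint smooth closed discs, and certain domains with point ends shielded by a labyrinth of discs (Alarcón–Forstnerič [AF2]);
- complements of certain Cantor sets in $\Sigma$ (Forstnerič [F]; see also [A]). Forstnerič's sets have almost full measure in a rectangle.

To my knowledge, the following questions have remained open.

1. [F, Problem 1.3] Can the Cantor set in $\hat{\mathbb C}$ have zero area?
2. [AF2, Problem 1.4(A)] Suppose a domain $M\subset\Sigma$ carries a nonconstant bounded harmonic function that extends to no larger domain. Must $M$ admit a complete bounded conformal minimal immersion into $\mathbb R^3$?
3. (Ros; see [AF2, §1]) What happens at a point end on which disc ends accumulate? The method of [AF2] fails when the point can be reached by a path of finite length in $\Sigma$.

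We settle the first two questions and answer the third in part.

For a conformal harmonic map $X$ on a planar domain, with branch points allowed, put $\phi=X_x-iX_y$. For $p\in\mathbb C^2$ let
$$\Phi(p)=\big(p_1^2-p_2^2,\ i(p_1^2+p_2^2),\ 2p_1p_2\big).$$
Call a conformal harmonic map into $\mathbb R^3$ **untwisted** if $\phi=\Phi(\psi)$ for a single-valued holomorphic $\psi$. This property is Möbius invariant, because the derivative of a Möbius map is a square.

**Theorem A.** *Let $h$ be a continuous increasing function with $h(t)=o(\sqrt t)$ as $t\to0$. Every $\Sigma$ contains a Cantor set $K$ with $\dim_HK=1/2$ and $\mathcal H^h(K)=0$ such that $\Sigma\setminus K$ admits a complete bounded conformal minimal immersion into $\mathbb R^3$. For $\Sigma=\hat{\mathbb C}$ the immersion can be chosen untwisted.*

By Painlevé's theorem, these surfaces carry no nonconstant bounded holomorphic function. So the conformal Calabi–Yau problem and its analogue for holomorphic curves have different answers.

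The obstructions come from a Schwarz lemma. For a closed round disc $D\subset\hat{\mathbb C}$, let $\lambda_D|dz|$ be the Poincaré metric of its complement. We normalize it so that $\lambda_D(z)=r/(|z-c|^2-r^2)$ when $D=\bar B(c,r)$.

**Theorem B.** *There is an absolute constant $\alpha_0\in(0,1/2)$ with the following property. Let $D_1,\dots,D_N$ be closed round discs, possibly overlapping. Let $X:\hat{\mathbb C}\setminus\bigcup D_j\to\mathbb R^n$ be conformal and harmonic with $|X|\le1$. Then*
$$|\phi|\le C_\alpha\Big(\sum_j\lambda_{D_j}^\alpha\Big)^{1/\alpha}$$
*for $\alpha=\alpha_0$. If $X$ is untwisted, this holds for every $\alpha\in(0,1/2)$. The constant depends only on $\alpha$.*

Call these exponents **admissible** for $X$. Let $A_k=\{2^{-k-1}\le|z|\le2^{-k}\}$. Let $\mathcal H^\alpha_\infty(E)$ be the infimum of $\sum r_j^\alpha$ over covers of $E$ by discs of radii $r_j$.

**Theorem C.** *Let $K\ni0$ be relatively closed in the unit disc $\mathbb D$. Let $X:\mathbb D\setminus K\to\mathbb R^n$ be bounded, conformal and harmonic, and let $\alpha$ be admissible. If*
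$$\sum_k2^k\,\mathcal H^\alpha_\infty(K\cap A_k)^{1/\alpha}<\infty,$$
*then some path in $\mathbb D\setminus K$ tending to $0$ has an image of finite length.*

Consequently, if a domain $\Sigma\setminus K$ admits a complete bounded conformal minimal immersion into some $\mathbb R^n$, then $\dim_HK\ge\alpha_0$. If $\Sigma=\hat{\mathbb C}$ and the immersion is untwisted, then $\dim_HK\ge1/2$. **Thus 1/2 is exactly the least possible dimension in the untwisted case.**

**Theorem D.** *Let $D_j=\bar B(z_j,r_j)\subset\mathbb C\setminus\{0\}$ be disjoint discs with $z_j\to0$, such that each $A_k$ meets a bounded number of them. Put $M=\hat{\mathbb C}\setminus(\{0\}\cup\bigcup D_j)$. Then $M$ admits a complete bounded conformal minimal immersion into some $\mathbb R^n$ if and only if*
$$\sum_j r_j/|z_j|=\infty .$$
*In that case $M$ has a complete bounded holomorphic embedding into $\mathbb C^3$. Otherwise $M$ is a counterexample to Question 2.*

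Two points remain open here. Without the untwisted hypothesis, I prove only that the infimum of possible dimensions lies in $[\alpha_0,1/2]$. I also do not decide whether divergence in Theorem D suffices in $\mathbb R^3$.

**Method.** The obstructions adapt the idea of Alarcón and Nadirashvili [AN]. They disprove completeness by finding one path of finite length: potential theory controls part of $dX$, and conformality controls the rest. Their potential-theoretic input is Bourgain's theorem on radial variation. Here Cartan's lemma and Cauchy's formula control everything except a flux term. That term vanishes in one direction, and conformality transfers the estimate to all directions (§3.2).

For Theorem A, we fill the holes of a minimal surface with a non-minimal surface and replace its mean curvature by $N$ small catenoidal necks. Each neck requires deleting a disc of radius about $N^{-2}$, which explains the exponent 1/2.

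## 2. Preliminaries

The map $\phi$ is holomorphic and $dX=\operatorname{Re}(\phi\,dz)$. Conformality gives
$$|\phi(z)|=\sqrt2\,|\operatorname{Re}(\omega\phi(z))|\qquad\text{whenever }|\omega|=1. \tag{1}$$
Since $X$ is single-valued,
$$\frac1{2\pi i}\oint\phi\,dz\in\mathbb R^n\qquad\text{for every closed curve.} \tag{2}$$

We use the spinor representation of surfaces [KS, Fr]. The map $\Phi$ is a two-sheeted covering from $\mathbb C^2\setminus\{0\}$ onto $\{v\in\mathbb C^3\setminus\{0\}:v\cdot v=0\}$, and $|\Phi(p)|=\sqrt2|p|^2$. Write $\Phi(p,q)$ for the associated symmetric bilinear map. Put $Jp=(-\bar p_2,\bar p_1)$, which is Hermitian-orthogonal to $p$.

**Lemma 1.** *For $p\ne0$, the vector $\Phi(p,q)$ is real if and only if $q\in\mathbb R\,Jp$.*

*Proof.* The vector
$$\nu=\Phi(p,Jp)=\big(-2\operatorname{Re}p_1\bar p_2,\ 2\operatorname{Im}p_1\bar p_2,\ |p_1|^2-|p_2|^2\big)$$
is real and nonzero. Differentiating $\Phi\cdot\Phi=0$ gives $\nu\cdot\Phi(p)=0$. So $\operatorname{Re}\Phi(p)$, $\operatorname{Im}\Phi(p)$, $\nu$ form a basis of $\mathbb R^3$. If $q=ap+cJp$, then $\Phi(p,q)=a\Phi(p)+c\nu$. This is real exactly when $a=0$ and $c\in\mathbb R$. ∎

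We use Cartan's lemma in the following form.

**Lemma 2.** *Let $\mu$ be a measure with finite support. Let $\mathcal B$ be a family of closed discs of bounded radii, each of positive mass. There is a finite disjoint subfamily such that the concentric open discs with five times the radii cover all centres of discs in $\mathcal B$.*

This is Vitali's covering lemma. The subfamily is finite because each of its discs contains an atom.

## 3. Proof of Theorem B

Put $W=(\sum\lambda_{D_j}^\alpha)^{1/\alpha}$. The ratio $|\phi|/W$ is Möbius invariant. It is bounded: in the spherical metric, $|\phi|$ is at most a constant divided by the distance to the boundary, and $W$ is at least such a quantity. Let $\Lambda$ be its supremum, which we may assume positive.

Move a point where the ratio is at least $\Lambda/2$ to $\infty$. Then $D_j=\bar B(z_j,r_j)$, and after a dilation $\sum r_j^\alpha=1$. Replace $X$ by $X/\Lambda$, and put $\varepsilon=1/\Lambda$ and $\mu=\sum r_j^\alpha\delta_{z_j}$. Then $\mu$ is a probability measure, $r_j\le1$, and
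$$|X|\le\varepsilon,\qquad \phi=bz^{-2}+O(z^{-3}),\qquad |b|\ge\tfrac12 .$$
Moreover,
$$|\phi(z)|\le\frac43\Big(\int|z-\zeta|^{-2\alpha}d\mu(\zeta)\Big)^{1/\alpha}\quad\text{if }|z-z_j|\ge2r_j\text{ for all }j. \tag{3}$$
We must bound $\varepsilon$ from below.

### 3.1. Untwisted maps, $\alpha<1/2$

Fix $\gamma\in(2\alpha,1)$. Constants in this subsection depend only on $\alpha$ and $\gamma$.

Apply Lemma 2 to the discs with $\mu(\bar B(z,s))\ge(s/2)^\gamma$. We obtain a finite union $E$ of open discs whose radii satisfy $\sum\rho_i^\gamma\le10^\gamma$. In particular $\sum\rho_i\le10$.

For $z\notin E$ we have $\mu(\bar B(z,s))<(s/2)^\gamma$ for all $s>0$. Hence $|z-z_j|\ge2r_j^{\alpha/\gamma}\ge2r_j$. Since $\gamma>2\alpha$, (3) gives $|\phi|,|\psi|\le C$ off $E$. At infinity, $\psi=\sigma/z+O(z^{-2})$ with $|\sigma|\ge1/2$.

Let $0<\eta<1$. Let $H$ be the union of the discs of $E$ with $\rho_i>\eta$. The remaining discs have total radius at most $C\eta^{1-\gamma}$. The collar
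$$U=\{z:\eta\le\operatorname{dist}(z,H)\le2\eta\}$$
has area at most $C\eta$.

Set $F=\phi\,1_{\mathbb C\setminus E}$ and $f=\psi\,1_{\mathbb C\setminus E}$. The distributions $\bar\partial F$ and $\bar\partial f$ are measures on $\partial E$, bounded by a constant times arclength. Their mass outside $\bar H$ is therefore at most $C\eta^{1-\gamma}$.

Let $F_\eta(z)$ be the mean of $F$ over $B(z,\eta)$. Then
$$F-F_\eta=k*\bar\partial F,\qquad k(z)=\frac1\pi\Big(\frac1z-\frac{\bar z}{\eta^2}\Big)1_{|z|<\eta},\qquad\|k\|_1\le2\eta .$$
Since $\phi=2\partial X$, Green's formula on $B(z,\eta)\setminus E$ gives $|F_\eta|\le C\varepsilon\eta^{-2}$. For $z\in U$, the disc $B(z,\eta)$ misses $\bar H$. Hence
$$\int_U|F|\le C\eta^{2-\gamma}+C\varepsilon\eta^{-1}.$$

Take a cutoff $0\le\chi\le1$ with $|\nabla\chi|\le1/\eta$ that vanishes within distance $\eta$ of $H$ and equals $1$ beyond distance $2\eta$. Then $\pi\sigma=\int\bar\partial(\chi f)$. Using $|f|^2\le|F|$ and Cauchy–Schwarz, we get
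$$\frac\pi2\le\frac1\eta\int_U|f|+C\eta^{1-\gamma}\le C\big(\eta^{1-\gamma}+\varepsilon\eta^{-2}\big)^{1/2}+C\eta^{1-\gamma}.$$
Fixing $\eta$ small gives a positive lower bound for $\varepsilon$.

### 3.2. General maps

All constants denoted by $C$ or $O(\cdot)$ are now absolute. Let $\tau>0$ be a small absolute constant, and put
$$t=\tau^7,\qquad t'=\tau/1000,\qquad L=2/t .$$
The exponent $\alpha$ will be chosen small in terms of $\tau$.

**Rescaling.** Let $R_0\ge0$ be the least radius of a closed disc of $\mu$-mass at least $2/3$. Translate its centre to $0$ and put $R=\max(R_0,L)$. Replace $X(z)$ by $RX(Rz)$, and push $\mu$ forward by $z\mapsto z/R$.

The coefficient $b$ is unchanged. Estimate (3) now holds whenever $|z-z_j|\ge2r_j/R$ for all $j$, where $z_j$ denotes the rescaled centre. We have $\mu(\bar B(0,1))\ge2/3$, and one of the following holds:

- (i) $R=L$, so $|X|\le L\varepsilon$;
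- (ii) $R=R_0$, so every closed disc of radius less than $1$ has mass less than $2/3$.

**Good points.** Write $\langle z\rangle=\max(1,|z|)$. For $\theta\in\{t,t'\}$, call $z$ *$\theta$-good* if
$$\mu\big(\bar B(z,s\langle z\rangle)\big)<s/\theta\qquad\text{for all }s>0 .$$
By Lemma 2, all points outside a finite union $E_\theta$ of open discs $B(c_i,\rho_i)$ are $\theta$-good, where
$$\sum_i\rho_i/\langle c_i\rangle\le5\theta. \tag{4}$$
At a $\theta$-good point, $|z-z_j|\ge\theta r_j^\alpha\ge tr_j\ge2r_j/R$. So (3) applies there.

Suppose that $z$ is $\theta$-good and that $\mu(\bar B(z,d\langle z\rangle))\le m$. Consider the increasing rearrangement on $(0,1)$ of $\zeta\mapsto|z-\zeta|/\langle z\rangle$ with respect to $\mu$. Its value at $v$ is at least $\theta v$, and is at least $d$ when $v>m$. Thus
$$\langle z\rangle^2|\phi(z)|\le\frac43\Big(\int_0^m(\theta v)^{-2\alpha}dv+(1-m)d^{-2\alpha}\Big)^{1/\alpha}.$$
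As $\alpha\to0$, this power mean tends to the geometric mean, which is at most $e^2\theta^{-2m}d^{-2(1-m)}$. Fix $\alpha=\alpha_0$ so small that
$$|\phi(z)|\le10\,\langle z\rangle^{-2}\theta^{-2m}d^{-2(1-m)} \tag{5}$$
holds in this situation for the two triples $(\theta,m,d)=(t,\frac13,\tau)$ and $(t',\frac23,\frac14)$.

**Heavy points.** Call $z$ *heavy* if $\mu(\bar B(z,\tau\langle z\rangle))>1/3$. This disc must meet $\bar B(0,1)$, so heavy points satisfy $|z|\le2$.

At non-heavy points of $\partial E_t$, (5) gives $|\phi|\le10\tau^{-6}\langle z\rangle^{-2}$. Hence, by (4), any union $\Gamma$ of arcs of $\partial E_t$ without heavy points satisfies
$$\int_\Gamma\langle z\rangle|\phi|\,|dz|\le C\tau. \tag{6}$$

**Case (i).** By (4), some circle $|z|=r$ with $3\le r\le4$ misses $\bar E_t$. Apply Cauchy's theorem outside this circle and $E_t$. By (6),
$$\oint_{|z|=r}z\phi\,dz=2\pi ib+O(\tau),\qquad\oint_{|z|=r}z^{-1}\phi\,dz=O(\tau).$$
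On the same circle,
$$-2\oint X\,dz=2\oint z\,dX=\oint z\phi\,dz+r^2\,\overline{\oint z^{-1}\phi\,dz}.$$
So $\pi\le16\pi L\varepsilon+C\tau$. For small $\tau$, this bounds $\varepsilon$ from below.

**Case (ii).** We show that this case is impossible. A maximal set of heavy points at mutual distances greater than $4\tau$ has at most two elements.

If it has two elements $\zeta_1,\zeta_2$ more than $20\tau$ apart, take closed discs $H_1,H_2$ centred at them, with radii in $[5\tau,10\tau]$. Otherwise take one closed disc $H_1$ with radius in $[25\tau,30\tau]$, centred at an element $\zeta_1$ of the set (or at $\zeta_1=0$ if the set is empty). In both cases the discs are disjoint and contain all heavy points.

By (4), the discs of $E_t$ and $E_{t'}$ that meet $B(0,3)$ have total diameter less than $\tau$. So we can choose the radii such that the circles $\partial H_i$ miss $\bar E_t\cup\bar E_{t'}$. By (ii) and the second instance of (5),
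$$|\phi|\le C\tau^{-4/3}\quad\text{on }\partial H_i,\qquad\text{so}\qquad\int_{\partial H_i}|z-\zeta_i||\phi|\,|dz|\le C\tau^{2/3}. \tag{7}$$

Put $a_i=\frac1{2\pi i}\oint_{\partial H_i}\phi\,dz$. These vectors are real by (2). If there is only one disc, put $H_2=\emptyset$, $a_2=0$ and $\zeta_2=\zeta_1$.

Apply Cauchy's theorem to $\phi$ and $z\phi$ outside $E_t\cup H_1\cup H_2$. With $\Gamma=\partial E_t\setminus(H_1\cup H_2)$, estimates (6) and (7) give
$$a_1+a_2=O(\tau),\qquad b=a_1(\zeta_1-\zeta_2)+O(\tau^{2/3}). \tag{8}$$
By (4), (6) and Fubini's theorem, there is a point $w\notin\bar E_t$ with $4<|w|<5$ and
$$\int_\Gamma\frac{|\phi(z)|}{|z-w|}|dz|\le C\tau .$$
Cauchy's formula at $w$ gives
$$\phi(w)=a_1\,\frac{\zeta_1-\zeta_2}{(w-\zeta_1)(w-\zeta_2)}+O(\tau^{2/3}). \tag{9}$$

The main term is a complex multiple of a real vector. Choose a unit $\omega\in\mathbb C$ whose product with this term is purely imaginary. Then the derivative of $X$ at $w$ in the direction $\omega$ is $O(\tau^{2/3})$. Conformality (1) now gives $\phi(w)=O(\tau^{2/3})$.

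By (9), $a_1(\zeta_1-\zeta_2)=O(\tau^{2/3})$. Then (8) gives $b=O(\tau^{2/3})$, which contradicts $|b|\ge1/2$ for small $\tau$. ∎

## 4. Proof of Theorem C

Assume $|X|\le1$. After dilating by a power of $2$, we may assume that $X$ is defined off $K$ in a neighbourhood of $\bar{\mathbb D}$ and that the series is as small as we wish.

For $k\ge0$, cover $K\cap A_k$ by finitely many discs $\bar B(z_j,r_j)$, $j\in I_k$, each meeting $A_k$. We can do this so that the numbers
$$c_k=\sum_{j\in I_k}(2^kr_j)^\alpha$$
satisfy $\sum c_k^{1/\alpha}<\infty$, with $\sup c_k$ as small as we wish.

Apply Theorem B to the discs $\{|z|\ge1\}$, $\bar B(0,2^{-m})$ and those indexed by $I_0,\dots,I_{m-1}$. Let $m\to\infty$. If $0<|z|\le1/2$ and $|z-z_j|\ge2r_j$ for all $j$, then $z\notin K$ and
$$|\phi(z)|^\alpha\le C\Big(1+\sum_jr_j^\alpha|z-z_j|^{-2\alpha}\Big). \tag{10}$$

For $k\ge1$, let $m_k$ be the mass of the measure
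$$\nu_k=\sum_{|l-k|\le3}\ \sum_{j\in I_l}(2^kr_j)^\alpha\delta_{z_j}.$$
By Lemma 2, outside discs of total radius at most $2^{-k}/100$ we have
$$\nu_k\big(\bar B(z,2^{-k}s)\big)\le500\,m_ks\qquad\text{for all }s>0. \tag{11}$$
Choose a circle $C_k\subset A_k$ centred at $0$ and a radial segment $S_k$ crossing $A_k\cup A_{k+1}$, both avoiding these discs.

Let $z\in C_k\cup S_k$ and $j\in I_l$. If $|l-k|\le3$, then (11) and the smallness of $m_k$ give $|z-z_j|\ge2r_j$. Since $2\alpha<1$, (11) also gives
$$\int\big(2^k|z-\zeta|\big)^{-2\alpha}d\nu_k(\zeta)\le Cm_k .$$
If $|l-k|>3$, then $|z-z_j|\ge c\max(2^{-k},2^{-l})\ge2r_j$. Thus (10) applies and yields
$$\Big(2^{-k}\sup_{C_k\cup S_k}|\phi|\Big)^\alpha\le C\Big(2^{-k\alpha}+\sum_l2^{-\alpha|k-l|}c_l\Big).$$

By Young's inequality, the right side is a sequence in $\ell^{1/\alpha}$. So the images of all the $C_k$ and $S_k$ have finite total length. Each $S_k$ meets $C_k$ and $C_{k+1}$, so their union contains a path tending to $0$. ∎

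## 5. Proof of Theorem D

Suppose that each $A_k$ meets at most $N$ discs.

**The convergent case.** Assume $\sum r_j/|z_j|<\infty$, and let $K=\hat{\mathbb C}\setminus M$. Then
$$\mathcal H^{\alpha_0}_\infty(K\cap A_k)^{1/\alpha_0}\le N^{1/\alpha_0}\sum_{D_j\cap A_k\ne\emptyset}r_j .$$
For large $j$, the disc $D_j$ meets at most two annuli $A_k$, and for these $2^{-k}$ is comparable to $|z_j|$. So Theorem C applies, and no bounded conformal minimal immersion of $M$ is complete.

Now let $g$ be a bounded holomorphic function on $\mathbb D$ whose natural boundary is $\partial\mathbb D$. The function
$$\operatorname{Re}\sum_j2^{-j}g\big(r_j/(z-z_j)\big)$$
is bounded and harmonic on $M$. It extends across no arc of any $\partial D_j$, because the sum of the other terms is harmonic near $D_j$. Every larger domain contains such an arc. So $M$ is a counterexample to Question 2.

**The divergent case.** Using only indices $j$ as large as we wish, choose finitely many numbers $0\le c_j\le r_j/|z_j|$ with $\sum c_j=1$. Put
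$$g(z)=\sum_j\frac{c_jz_j}{z_j-z}.$$
Then $g(0)=1$, and $g$ can be made arbitrarily small outside any given neighbourhood of $0$.

We also have $|g|\le2+3N$ on $M$. Indeed, the terms with $|z-z_j|\ge|z_j|/2$ contribute at most $2$. There are at most $3N$ other terms, each of modulus at most $1$.

Inductively choose such functions $g_i$ and radii $\rho_0>\rho_1>\dots\to0$ with
$$|g_i|\le10^{-i}\ \text{ for }|z|\ge\rho_{i-1},\qquad|g_i-1|\le10^{-i}\ \text{ for }|z|\le\rho_i .$$
The sum $f=\sum_{i\ge1}(-1)^{i-1}g_i$ is bounded on $M$ and holomorphic away from $0$ and the $z_j$. On $|z|=\rho_i$, it is within $1/9$ of $1$ for odd $i$ and within $1/9$ of $0$ for even $i$.

Jones [J] constructed a bounded holomorphic map $F:\mathbb D\to\mathbb C^2$ under which every path tending to $\partial\mathbb D$ has infinite length. Scale it so that $|F|\le1/10$. Define the bounded holomorphic embedding
$$Z(z)=\Big(\frac{r_1}{z-z_1},\ (f(z),0)+\sum_{j\ge1}2^{-j}F\Big(\frac{r_j}{z-z_j}\Big)\Big)\in\mathbb C\times\mathbb C^2 .$$

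Suppose a divergent path has a $Z$-image of finite length. The first coordinate shows that the path has finite spherical length, so it converges to a point of $\partial M$. This point is not $0$, because the second coordinate changes by at least $1/2$ between consecutive circles $|z|=\rho_i$. It is not on $\partial D_j$ either: the $j$th term gives infinite length there, while the rest of $Z$ is locally Lipschitz. Hence $Z$ is complete. ∎

## 6. Filling holes with catenoidal necks

Let $\mathbb B$ be the open unit ball of $\mathbb R^3$, and let $h$ be as in Theorem A.

**Proposition 3.** *Let $M\subset\mathbb C$ be a compact smoothly bounded domain in the interior of a closed square $Q$. Let $X$ be an untwisted conformal minimal immersion of a neighbourhood of $M$ into $\mathbb B$. For every $\varepsilon>0$ there are*

- *finitely many disjoint closed discs $\Delta_j\subset\operatorname{int}Q\setminus M$ whose radii satisfy $\sum h(r_j)<\varepsilon$, and*
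- *an untwisted conformal minimal immersion $X'$ of $\operatorname{int}Q$ minus the centres of the $\Delta_j$,*

*such that $|X'-X|<\varepsilon$ on $M$ and $X'$ takes values in $\mathbb B$ outside the interiors of the $\Delta_j$.*

The proof uses two classical facts about maps from a compact planar domain into $\mathbb R^3$; see also [EM].

**Hirsch's theorem [H].** Let $Y$ be a continuous map, and let $\mathcal L$ be a continuous field of injective linear maps $\mathbb R^2\to\mathbb R^3$. Suppose that, near a closed set, $Y$ is smooth and $\mathcal L=dY$. Then $Y$ is a uniform limit of smooth immersions that agree with $Y$ near that set.

**The Nash–Kuiper step [Ku].** Let $Y$ be a smooth immersion, $a\ge0$ a smooth function and $\ell$ a linear function. There are smooth immersions, uniformly close to $Y$ and equal to $Y$ off $\operatorname{supp}a$, whose induced metrics are arbitrarily uniformly close to $|dY|^2+a^2d\ell^2$.

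### Step 1. A conformal extension that need not be minimal

We construct a smooth conformal immersion $Y$ of a neighbourhood of $Q$ into $\mathbb B$. It will be harmonic near $M$ and satisfy $|Y-X|<\varepsilon/2$ on $M$. The use of corrugations to adjust a conformal structure goes back to Garsia [G].

Choose slightly larger compact domains $M\Subset M_1\Subset M_2$ and a closed disc $Q'$ containing $Q$ in its interior. The spinor of $X$ extends from a neighbourhood of $M_2$ to a continuous map $\tilde\psi:Q'\to\mathbb C^2\setminus\{0\}$, since the target is simply connected. Also $X$ extends continuously to a map $Q'\to\mathbb B$.

Hirsch's theorem, with $\mathcal L=\operatorname{Re}(\Phi(\tilde\psi)dz)$, gives an immersion $Y_0:Q'\to\mathbb B$ equal to $X$ on $M_2$. Write its metric as $E\,dx^2+2F\,dx\,dy+G\,dy^2$.

Let $\chi\ge0$ be smooth, equal to $0$ near $M_1$ and equal to $1$ outside $M_2$. For a large constant $A$, add to this metric the form
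$$\chi^2\Big[(A+G-E)dx^2+A\,dy^2+\tfrac{A-F}2(dx+dy)^2+\tfrac{A+F}2(dx-dy)^2\Big].$$
Since $E=G$ and $F=0$ on $M_2$, the sum is $(G+2A\chi^2)|dz|^2$. Four Nash–Kuiper steps therefore give immersions $Y_i:Q'\to\mathbb B$, equal to $X$ on $M_1$, whose metrics have Beltrami coefficients tending uniformly to $0$.

Multiply these coefficients by a fixed cutoff that equals $1$ near $Q$ and is supported inside $Q'$. The normalized solutions $g_i$ of the Beltrami equations are smooth diffeomorphisms of $\mathbb C$, holomorphic in $\operatorname{int}M_1$. They and their inverses tend locally uniformly to the identity [AB]. For large $i$, the map $Y=Y_i\circ g_i^{-1}$ has the required properties.

### Step 2. An integral equation

Since $Q$ is simply connected, $2\partial Y=\Phi(\psi)$ for a smooth nowhere vanishing $\psi$. The vector $2\Phi(\psi,\bar\partial\psi)=\frac12\Delta Y$ is real. Lemma 1 gives the Dirac equation
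$$\bar\partial\psi=\pi uJ\psi,$$
where $u$ is smooth, real and zero near $M$.

On $L^4=L^4(Q;\mathbb C^2)$, define the real-linear operator
$$Tf(z)=\int_Q\frac{u(\zeta)Jf(\zeta)}{z-\zeta}\,dA(\zeta).$$
It maps $L^4$ boundedly into $C(Q)$. The function $P=\psi-T\psi$ is continuous on $Q$ and holomorphic inside.

Divide $Q$ into congruent squares $Q_j$ with side $\delta$ and centres $z_j$. For $z\in Q_j$ put
$$T_\delta f(z)=\sum_{k\ne j}\frac1{z_j-z_k}\int_{Q_k}uJf\,dA .$$
The kernels of $T$ and $T_\delta$ differ by at most $C\min(|z-\zeta|^{-1},\delta|z-\zeta|^{-2})$. Hölder's inequality gives
$$\|T_\delta-T\|_{L^4\to L^\infty}\le C\delta^{1/2}. \tag{12}$$
In particular, $T$ is compact on $L^4$.

**Claim.** *The range of $I-T$ and the $\mathbb C^2$-valued polynomials together span $L^4$.*

The range is closed and has finite codimension, so the span is closed. Suppose that $g\in L^{4/3}$ annihilates it under the pairing $\operatorname{Re}\int g\cdot f$. Put
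$$G(\zeta)=\int_Q\frac{g(z)}{z-\zeta}\,dA(z).$$
Annihilating the polynomials gives $G=0$ off $Q$. Annihilating the range gives $g=-uJG$. The Hardy–Littlewood–Sobolev inequality gives $G\in L^4$. Hence $g\in L^4$, and $G$ is continuous. Moreover $|\bar\partial G|=\pi|g|\le C|G|$.

Carleman's unique continuation argument now shows that $G=0$. Otherwise, let $x_0$ be the maximum of $\operatorname{Re}z$ on $\operatorname{supp}G$, and put $G_s=e^{s(z-x_0)}G$ for $s>0$. The Cauchy–Pompeiu formula gives
$$|G_s(w)|\le C\int_Q\frac{|G_s(z)|}{|z-w|}\,dA(z).$$
For a small $d>0$ independent of $s$, the strip $x_0-d<\operatorname{Re}z\le x_0$ contributes at most $\frac12\sup|G_s|$. Therefore $\sup|G_s|\le C'e^{-sd}$. Letting $s\to\infty$ shows that $G=0$ for $\operatorname{Re}z>x_0-d$, a contradiction. So $g=0$, which proves the claim.

### Step 3. The discrete equation

By the claim, there is a finite-dimensional real space $V$ of polynomials such that $(f,q)\mapsto f-Tf-q$ maps $L^4\oplus V$ onto $L^4$. Its kernel is finite-dimensional, so it has a bounded right inverse.

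For continuous $q$, let $[q]_\delta$ be the function equal to $q(z_j)$ on $Q_j$. By (12), the operators $(f,q)\mapsto f-T_\delta f-[q]_\delta$ have uniformly bounded right inverses for small $\delta$. Also $\psi-T_\delta\psi-[P]_\delta\to0$ uniformly. Hence there are $f_\delta\to\psi$ in $L^4$ and $q_\delta\to0$ in $V$ with
$$f_\delta=T_\delta f_\delta+[P+q_\delta]_\delta .$$
This equation shows that $f_\delta$ equals a constant $\sigma_j$ on each $Q_j$. Together with (12), it also shows that $f_\delta\to\psi$ uniformly.

Put $m_j=\int_{Q_j}u\,dA$. These numbers are real and $O(\delta^2)$. The equation reads
$$\sigma_j=(P+q_\delta)(z_j)+\sum_{k\ne j}\frac{m_kJ\sigma_k}{z_j-z_k}. \tag{13}$$
Related algebraic systems describe minimal spheres with catenoidal ends [KUY]. Define
$$\psi_\delta(z)=P(z)+q_\delta(z)+\sum_k\frac{m_kJ\sigma_k}{z-z_k}.$$

By (13), the constant term of $\psi_\delta$ at $z_j$ is $\sigma_j$. So the residue of $\Phi(\psi_\delta)$ at $z_j$ is $2m_j\Phi(\sigma_j,J\sigma_j)$, which is real by Lemma 1. Therefore
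$$X_\delta=\operatorname{Re}\int\Phi(\psi_\delta)\,dz$$
is a single-valued untwisted conformal harmonic map away from the poles. It is $C^1$ up to $\partial Q$. Normalize it to agree with $Y$ at a corner of $Q$.

### Step 4. Estimates

For $z\in Q_j$, replacing $z$ by $z_j$ in the terms with $k\ne j$ changes their sum by at most
$$C\sum_{k\ne j}\frac{\delta^3}{|z_j-z_k|^2}=O\big(\delta\log(1/\delta)\big).$$
Thus, uniformly in $j$ and $z\in Q_j$,
$$\psi_\delta(z)=\sigma_j+\frac{m_jJ\sigma_j}{z-z_j}+o(1). \tag{14}$$
The first two terms are orthogonal, so $|\psi_\delta|\ge\min_Q|\psi|-o(1)>0$. Hence $X_\delta$ is an immersion.

Let $Z_\delta$ be the union of all edges of the grid and all squares with $m_j=0$. For small $\delta$, it contains $M$. By (14), $\sup_{Z_\delta}|\psi_\delta-\psi|\to0$. Every point of $Z_\delta$ is joined to the chosen corner by a path in $Z_\delta$ of bounded length. Hence $\sup_{Z_\delta}|X_\delta-Y|\to0$.

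Now let $z\in Q_j$ with $|z-z_j|\ge r$. Integrating radially outwards from $z$ to $\partial Q_j$ gives
$$|X_\delta(z)-Y(z)|\le o(1)+C\int_r^\delta\Big(1+\frac{\delta^4}{s^2}\Big)ds\le o(1)+\frac{C\delta^4}r .$$
Take $r=A'\delta^4$, with $A'$ fixed so large that $C/A'<\frac12\operatorname{dist}(Y(Q),\partial\mathbb B)$. Let $\Delta_j=\bar B(z_j,r)$ for those $j$ with $m_j\ne0$. There are $O(\delta^{-2})$ such discs, and
$$\delta^{-2}h(A'\delta^4)\to0 .$$
For small $\delta$, the map $X'=X_\delta$ proves Proposition 3. ∎

## 7. Proof of Theorem A

We follow the inductive scheme of [F], with Proposition 3 as the new step. We need the following result.

**Lemma 4** ([ADFL, Lemma 4.1], in the form [F, Lemma 2.7]). *Let $M$ be a compact bordered Riemann surface and $p$ an interior point. Every conformal minimal immersion $M\to\mathbb R^3$ of class $C^1$ can be approximated uniformly on $M$ by such immersions for which the intrinsic distance from $p$ to $\partial M$ is arbitrarily large.*

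Add $\sqrt t/\log(e+1/t)$ to $h$. We still have $h(t)=o(\sqrt t)$. Now $h(t)\ge t$ for small $t$, and $\mathcal H^h(K)=0$ implies $\dim_HK\le1/2$.

**The sphere.** Fix a finite set $S\subset\hat{\mathbb C}\setminus\{0\}$ containing $\infty$. We construct $K\supset S$.

We define compact domains $M_k$ disjoint from $S$. Each is obtained from a disc $\{|z|\le L_k\}$ by deleting finitely many open round discs whose closures are disjoint and lie in its interior. We also define untwisted conformal minimal immersions $X_k$ of neighbourhoods of $M_k$ into $\mathbb B$.

Start with a small disc $M_0$ about $0$ and a flat immersion $X_0$. For $k\ge1$ we require:

1. $M_{k-1}\subset\operatorname{int}M_k$, and each component of $\hat{\mathbb C}\setminus M_{k-1}$ contains at least two components of $\hat{\mathbb C}\setminus M_k$.
2. $L_k>k$, and the radii of the deleted discs satisfy $\sum h(r_j)<1/k$.
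3. $\|X_k-X_{k-1}\|_{C^1(M_{k-1})}<\varepsilon_k$, where $\varepsilon_k>0$ may be prescribed after stage $k-1$.
4. The $X_k$-distance from $0$ to $\partial M_k$ exceeds $k$.

To carry out stage $k$, apply Proposition 3 to a slight enlargement of $M_{k-1}$ and a large square. Uniform approximation on the enlargement gives $C^1$ approximation on $M_{k-1}$.

The discs $\Delta_j$ have arbitrarily small total radius. So we can choose $L_k>\max(k,L_{k-1})$ such that the circle $|z|=L_k$ lies inside the square and misses both $S$ and these discs. Delete from $\{|z|\le L_k\}$ the interiors of the $\Delta_j$ that it contains. Enlarge them slightly and delete finitely many further tiny discs, so that the resulting domain $M'$ misses $S$ and satisfies conditions 1 and 2.

Apply Lemma 4 on $M'$, and then shrink $M'$ slightly to obtain $M_k$. If the approximation is close enough, conditions 1–4 hold and the image stays in $\mathbb B$.

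The new immersion is still untwisted. Indeed, on a fixed compact deformation retract of $\operatorname{int}M'$, its derivative $\phi$ is uniformly close to the previous one. The two are therefore homotopic through nonzero null vectors, so the new derivative also lifts through the covering $\Phi$. This completes stage $k$.

Let $K=\hat{\mathbb C}\setminus\bigcup M_k$. By conditions 1 and 2, $K$ is a Cantor set containing $S$, and $\mathcal H^h(K)=0$.

Choose the $\varepsilon_k$ to decrease sufficiently fast. Then $X_k$ converges locally uniformly to a conformal harmonic map $X:\hat{\mathbb C}\setminus K\to\bar{\mathbb B}$ with $|dX|\ge\frac12|dX_k|$ on $M_k$ for every $k$. So $X$ is an immersion. The $X$-distance from $0$ to $\partial M_k$ is at least $k/2$, so $X$ is complete.

The spinors of the $X_k$ are locally bounded. A subsequence converges, so $X$ is untwisted. Theorem C now gives $\mathcal H^\alpha_\infty(K)>0$ for every $\alpha<1/2$. Hence $\dim_HK=1/2$.

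**General $\Sigma$.** Choose a nonconstant meromorphic function $f:\Sigma\to\hat{\mathbb C}$ for which $0$ is a regular value. Carry out the construction with $S$ containing all critical values of $f$.

Since $f$ is a finite open map, $f^{-1}(K)$ is a Cantor set, and so its complement is connected. Since $f$ is locally bi-Lipschitz off a finite set, $f^{-1}(K)$ has dimension $1/2$ and zero $\mathcal H^h$-measure. Finally,
$$f:\Sigma\setminus f^{-1}(K)\to\hat{\mathbb C}\setminus K$$
is a finite unbranched covering. Therefore $X\circ f$ is a complete bounded conformal minimal immersion. ∎

## References

[AB] L. Ahlfors, L. Bers, *Riemann's mapping theorem for variable metrics*, Ann. of Math. 72 (1960).

[A] A. Alarcón, *Complete minimal surfaces with Cantor ends in minimally convex domains*, arXiv:2410.13687.

[ADFL] A. Alarcón, B. Drinovec Drnovšek, F. Forstnerič, F. J. López, *Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves*, Proc. London Math. Soc. 111 (2015); arXiv:1503.00775.

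[AF1] A. Alarcón, F. Forstnerič, *The Calabi–Yau problem, null curves, and Bryant surfaces*, Math. Ann. 363 (2015).

[AF2] A. Alarcón, F. Forstnerič, *The Calabi–Yau problem for Riemann surfaces with finite genus and countably many ends*, Rev. Mat. Iberoam. 37 (2021); arXiv:1904.08015.

[AN] A. Alarcón, N. Nadirashvili, *Limit sets for complete minimal immersions*, Math. Z. 258 (2008); arXiv:math/0612149.

[EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-Principle*, Amer. Math. Soc., 2002.

[F] F. Forstnerič, *The Calabi–Yau problem for minimal surfaces with Cantor ends*, Rev. Mat. Iberoam. 39 (2023), 2067–2077; arXiv:2202.07601.

[Fr] T. Friedrich, *On the spinor representation of surfaces in Euclidean 3-space*, J. Geom. Phys. 28 (1998), 143–157.

[G] A. M. Garsia, *An imbedding of closed Riemann surfaces in Euclidean space*, Comment. Math. Helv. 35 (1961).

[H] M. W. Hirsch, *Immersions of manifolds*, Trans. Amer. Math. Soc. 93 (1959).

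[J] P. W. Jones, *A complete bounded complex submanifold of $\mathbb C^3$*, Proc. Amer. Math. Soc. 76 (1979).

[KUY] S. Kato, M. Umehara, K. Yamada, *General existence of minimal surfaces of genus zero with catenoidal ends and prescribed flux*, arXiv:dg-ga/9709007.

[Ku] N. H. Kuiper, *On $C^1$-isometric imbeddings I, II*, Indag. Math. 17 (1955).

[KS] R. Kusner, N. Schmitt, *The spinor representation of surfaces in space*, arXiv:dg-ga/9610005.

[N] N. Nadirashvili, *Hadamard's and Calabi–Yau's conjectures on negatively curved and minimal surfaces*, Invent. Math. 126 (1996).
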